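\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{re}[thm]{Remark}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\End}{\operatorname{End}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\inj}[1]{\|#1\|_{\mathrm{inj}}}
\newcommand{\Yp}[2][k]{Y_{#2}^{\leq #1}}

\begin{document}

\title{Tensors with low-rank flattenings\\ are close to low-rank tensors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A tensor of small rank remains of small rank when flattened into a
matrix. We prove a Euclidean converse with nearly polynomial loss: if
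all flattenings of a complex tensor of norm one have rank at most $k$,
then it lies within distance $\eps$ of a tensor of rank
$k^{O(\log\log k)}\eps^{-O(1)}$, whatever the number and the dimensions
of the factors. We also show that the worst-case correlation of such a
$p$-tensor with pure tensors is $k^{-\Theta(\log\min(p,\log k))}$, and
we prove an Eckart--Young theorem for arbitrary $p$-tensors in which the
exponent of $k$ is $O(\log p)$ instead of $p-1$. The proofs use
contractions to pass to an osculating space of the Segre variety of
logarithmic order, and then repeatedly halve the number of factors.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Draisma and Kuttler \cite{DK} proved that tensors of border rank at most
$k$ are cut out by equations whose degree depends on $k$ only. Their
argument takes place inside the \emph{flattening variety}, which is
defined by the $(k+1)\times(k+1)$-minors of all flattenings. These minors
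are explicit, whereas the remaining equations come from a Noetherianity
argument. It is therefore natural to ask how much the minors alone say
about rank. In this paper we show that, in the Euclidean sense, they
determine it up to a nearly polynomial loss.

Let $V_1,\ldots,V_p$ be finite-dimensional complex Hilbert spaces, and put
$V_I:=\bigotimes_{j\in I}V_j$ for $I\subseteq[p]:=\{1,\ldots,p\}$.
Elements of $V_{[p]}$ are \emph{$p$-tensors}, those of the form
$v_1\otimes\cdots\otimes v_p$ are \emph{pure}, and the \emph{rank} of a
tensor is the least number of pure tensors that add up to it. Each
partition $[p]=I\sqcup J$ turns a tensor into a matrix in
$V_I\otimes V_J$, called a \emph{flattening}. We write $\Yp{p}$ for the
class of $p$-tensors all of whose flattenings have rank at most $k$. It
contains the tensors of border rank at most $k$. Equality holds for
$k\leq2$ \cite{LM} and fails already for $k=3$ \cite{Str}. All logarithms
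are to the base $2$, and the letter $C$, with or without an index,
denotes absolute constants.

The next example shows what kind of loss to expect.

\begin{ex}\label{ex:det}
The normalised determinant
\[ \mathrm{det}_n:=\frac1{\sqrt{n!}}\sum_{\pi\in S_n}
\operatorname{sgn}(\pi)\,e_{\pi(1)}\otimes\cdots\otimes e_{\pi(n)} \]
has flattenings of rank $\binom n{|I|}$, so it lies in $\Yp{n}$ for
$k=2^n$. By Hadamard's inequality its inner product with a pure tensor of
norm one has modulus at most $1/\sqrt{n!}=k^{-(1/2-o(1))\log\log k}$.
\end{ex}

Our first theorem says that, apart from the constant in the exponent,
nothing worse can happen.

\begin{thm}[Main Theorem I]
Let $k\geq2$ and $0<\eps<1$. For every $p$ and every $\omega\in\Yp{p}$ of
norm one there are pure tensors $\omega_1,\ldots,\omega_R$ with
\[ \Big\|\omega-\sum_{r=1}^R\omega_r\Big\|\leq\eps,\qquad
R\leq k^{8\log\log k}(k/\eps)^C,\qquad
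\sum_{r=1}^R\|\omega_r\|\leq k^{4\log\log k}(k/\eps)^C. \]
Moreover, $\omega$ lies within distance $\eps$ of a tensor of rank at most
$\lceil k^{4\lceil\log p\rceil}\eps^{-4}\rceil$.
\end{thm}

The first two bounds involve neither $p$ nor the dimensions of the $V_j$.
The bound on the norms of the terms is of interest even when $\omega$ has
border rank at most $k$, since approximations by $k$ terms may have
diverging summands \cite{dSL}. By Example~\ref{ex:det}, the factor
$\log\log k$ in that bound cannot be removed. Two further main theorems
are stated in Section~\ref{sec:Tensors}, and Table~\ref{tab:bounds}
compares all three with the classical estimates.

\begin{table}[ht]
\begin{tabular}{l|l|l}
 & classical & this paper\\ \hline
terms needed for error $\eps$ & $k^{p-1}$ &
 $k^{O(\log q)}\eps^{-O(1)}$\\
correlation with a pure tensor & $\geq k^{-(p-1)/2}$ &
 $k^{-\Theta(\log q)}$ in the worst case\\
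Eckart--Young: rank & $k^{p-1}$ & $(kl/\eps)^{O(l)}$\\
Eckart--Young: error & $\sqrt p\,\eta$ & $2l\eta+\eps$
\end{tabular}
\medskip
\caption{Here $p\geq 2$, $k\geq4$, $q=\min(p,\lfloor\log k\rfloor)$ and
$l=\lceil\log p\rceil$. The first two rows concern unit tensors in
$\Yp{p}$; the last two concern unit tensors whose flattenings lie within
$\eta$ of matrices of rank $k$. The classical bounds come from the
higher-order singular value decomposition \cite{HOSVD}; see also
\cite{Qi}.}
\label{tab:bounds}
\end{table}

For a homogeneous polynomial, regarded as a symmetric tensor, the
flattenings are the catalecticant matrices and the Euclidean norm is the
Bombieri norm. We obtain the following converse to the method of partial
derivatives.

\begin{cor}\label{cor:Waring}
Let $k\geq2$ and $0<\eps<1$, and let $f$ be a complex form of Bombieri
norm one, of any degree $p$ and in any number of variables. If the partial
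derivatives of $f$ of each order span a space of dimension at most $k$,
then $f$ lies within distance $\eps$ of a sum of at most
$k^{8\log\log k}(k/\eps)^C$ $p$-th powers of linear forms.
\end{cor}

Let us describe the closest earlier work. For \emph{exact}
decompositions, a form of degree $p$ and border Waring rank $k$ has Waring
rank at most $p\,4^k$ by \cite{DGIJL}, and at most $p\,k^{O(\sqrt k)}$ by
\cite{Shp}. The comparison of flattening rank with rank is also studied in
the language of read-once branching programs \cite{RT}. On the metric side,
the product test of Harrow and Montanaro \cite{HM}, analysed optimally in
\cite{BJW}, is a robust form of the case $k=1$. The quantity behind that
test reappears as the swap norm of Bhangale, Khot, Liu and Minzer
\cite{BKLM}, whose inverse theorems relate it, with at least exponential
losses, to product functions multiplied by functions of low degree.
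Section~\ref{sec:Osc} is in the spirit of these works. Our essential
outside ingredient is the recent theorem of \cite{Conj} that the injective
norm becomes multiplicative once each tensor is paired with its conjugate.

Here is the plan. Section~\ref{sec:Tensors} reduces approximation to a
statement about correlation, and contains Main Theorems II and III.
Section~\ref{sec:Norm} presents the multiplicative norm of \cite{Conj}. In
Section~\ref{sec:Fold} we show that halving the number of factors costs
only a factor $k$ in the dual norm; this accounts for the exponent
$\log p$. In Section~\ref{sec:Osc} we show how to replace $p$ by
$O(\log(k/\eps))$. Section~\ref{sec:Proofs} assembles the proofs, and
Section~\ref{sec:Exact} explains what they leave open.

\section{Tensors, correlation, and approximation}\label{sec:Tensors}

Inner products are antilinear in the first argument. The \emph{injective
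norm} $\inj{\chi}$ of a tensor $\chi$ is the maximum of $|\la v,\chi\ra|$
over pure $v$ of norm one. For a unit tensor it measures the quality of the
best approximation of rank one.

\begin{thm}[Main Theorem II]
Let $p\geq2$, $k\geq4$ and $q:=\min(p,\lfloor\log k\rfloor)$. Let
$\alpha(p,k)$ be the infimum of $\inj{\omega}$ over all unit tensors
$\omega\in\Yp{p}$, with factors of any dimensions. Then
\[ k^{-C\log q}\leq\alpha(p,k)\leq k^{-(\log q)/16}. \]
\end{thm}

In the language of quantum states: if the Schmidt rank across every cut is
at most $2^s$, then the geometric measure of entanglement
$-2\log\inj{\omega}$ is $O(s\log s)$ for any number of parties, and this
order is attained.

The third theorem applies to all tensors. Let $\eta_k(\omega)$ be the
largest distance from a flattening of $\omega$ to the matrices of rank at
most $k$. This number can be read off from singular values, and it is a
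lower bound for the distance from $\omega$ to the tensors of rank at most
$k$.

\begin{thm}[Main Theorem III]
Let $p,k\geq2$, $l:=\lceil\log p\rceil$ and $0<\eps<1$. Every $p$-tensor
$\omega$ of norm one lies within distance $2l\,\eta_k(\omega)+\eps$ of a
tensor of rank at most $(kl/\eps)^{Cl}$.
\end{thm}

We will use two products. For a $p$-tensor $\chi$ and a $p'$-tensor $\psi$,
the product $\chi\otimes\psi$ is a $(p+p')$-tensor. For
$\chi\in\bigotimes_{j\leq p}V_j$ and $\psi\in\bigotimes_{j\leq p}W_j$, the
\emph{Kronecker product} $\chi\boxtimes\psi$ is the same vector regarded as
a $p$-tensor in $\bigotimes_{j\leq p}(V_j\otimes W_j)$. Both products
multiply the ranks of corresponding flattenings. Merging factors, and
contracting some factors along a pure tensor, do not increase the largest
rank of a flattening. Adding one-dimensional factors changes none of the
quantities in this paper.

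Our approximations all come from the following standard lemma. Its second
step is Maurey's sampling argument \cite{Pis}.

\begin{lm}\label{lm:Maurey}
Suppose that $|\la\chi,\omega\ra|\leq\eps\|\chi\|+B\inj{\chi}$ for all
$\chi$. Then for each $R\geq1$ the tensor $\omega$ lies within distance
$\eps+B/\sqrt R$ of a sum of $R$ pure tensors of norm $B/R$.
\end{lm}

\begin{proof}
The right-hand side is the support function of the Minkowski sum of the
ball of radius $\eps$ and the convex hull of the pure tensors of norm $B$.
So $\omega$ lies in that sum: it is within $\eps$ of the mean of a random
pure tensor of norm $B$. The average of $R$ independent samples has
expected squared distance at most $B^2/R$ from this mean.
\end{proof}

\section{A multiplicative norm}\label{sec:Norm}

Following \cite{Conj}, put
$\gamma(\chi):=\inj{\chi\boxtimes\bar\chi}^{1/2}$. We identify
$V\otimes\bar V$ with $\End(V)$, carrying the Hilbert--Schmidt norm. Then
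\[ \la a_1\otimes\cdots\otimes a_p,\chi\boxtimes\bar\chi\ra
=\la(a_1\otimes\cdots\otimes a_p)\chi,\chi\ra. \]
For an operator $a$ we write $|a|:=(a^*a)^{1/2}$.

\begin{lm}\label{lm:Schwarz}
If $\Omega$ is positive semidefinite, then
$|\tr(\Omega a)|^2\leq\tr(\Omega|a|)\tr(\Omega|a^*|)$. If $\Omega$ is
positive definite and equality holds, then $a$ is a scalar multiple of
$|a|$.
\end{lm}

\begin{proof}
Write $a=u|a|$ with $u$ unitary, so that $|a^*|=u|a|u^*$, and apply
Cauchy--Schwarz to $|a|^{1/2}u^*\Omega^{1/2}$ and $|a|^{1/2}\Omega^{1/2}$.
If equality holds and $\Omega$ is invertible, then
$|a|^{1/2}u^*=c|a|^{1/2}$ for a scalar $c$, whence $a=\bar c|a|$.
\end{proof}

Let $\mathcal C$ be the convex hull of the operators
$a=a_1\otimes\cdots\otimes a_p$ in which each $a_j$ is positive
semidefinite of Hilbert--Schmidt norm one. The lemma with
$\Omega=\chi\chi^*$ gives
\begin{equation}\label{eq:gamma}
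\gamma(\chi)^2=\max_{\sigma\in\mathcal C}\la\chi,\sigma\chi\ra
=\max_a\|a^{1/2}\chi\|^2.
\end{equation}
Projections onto pure unit tensors are among the operators $a$. Conversely,
each $a^2$ is a convex combination of such projections, so that
$\la\chi,a\chi\ra\leq\|\chi\|\|a\chi\|\leq\|\chi\|\inj{\chi}$. Hence
$\gamma$ is a norm, and
\begin{equation}\label{eq:compare}
\inj{\chi}\leq\gamma(\chi)\leq(\|\chi\|\inj{\chi})^{1/2}\leq\|\chi\|.
\end{equation}
Let $\gamma^*(\phi):=\max\{|\la\chi,\phi\ra|:\gamma(\chi)\leq1\}$ be the
dual norm. For $p=1$ both norms are Euclidean. By \eqref{eq:gamma}, the unit
ball of $\gamma^*$ is the convex hull of the tensors $a^{1/2}\xi$ with
$\|\xi\|\leq1$. This implies
\begin{equation}\label{eq:dualprod}
\gamma^*(\phi\otimes\psi)\leq\gamma^*(\phi)\gamma^*(\psi).
\end{equation}

\begin{lm}\label{lm:DualToRank}
If $\gamma^*(\phi)\leq\Gamma$, then $\phi$ lies within distance $\eps$ of a
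tensor of rank at most $\lceil\Gamma^4\eps^{-4}\rceil$.
\end{lm}

\begin{proof}
By \eqref{eq:compare} we have
$|\la\chi,\phi\ra|\leq\frac\eps2\|\chi\|+\frac{\Gamma^2}{2\eps}\inj{\chi}$.
Apply Lemma~\ref{lm:Maurey}.
\end{proof}

\begin{thm}[\cite{Conj}]\label{thm:Mult}
For all $p$-tensors $\chi\in\bigotimes V_j$ and $\psi\in\bigotimes W_j$ we
have $\gamma(\chi\boxtimes\psi)=\gamma(\chi)\gamma(\psi)$.
\end{thm}

This theorem and \eqref{eq:compare} are not ours. Since everything below
rests on the theorem, we supply a proof; it uses reflection positivity, as
in the chessboard estimates of \cite{FILS}.

\begin{proof}
The injective norm is clearly supermultiplicative under $\boxtimes$, so only
$\leq$ needs proof. Assume $\chi,\psi\neq0$, and consider the $p$-tensor
\[ Z:=(\chi\boxtimes\bar\chi)^{\boxtimes N}\boxtimes
(\psi\boxtimes\bar\psi)^{\boxtimes N} \]
with factors $H_j:=\End(V_j)^{\otimes N}\otimes\End(W_j)^{\otimes N}$. It
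satisfies $\inj Z\geq\gamma(\chi\boxtimes\psi)^{2N}$. Call a tuple of unit
vectors $a_j\in H_j$ \emph{optimal} if $|\la\bigotimes a_j,Z\ra|=\inj Z$.
We claim that some optimal tuple has
$a_j\in S^N\End(V_j)\otimes S^N\End(W_j)$ for all $j$.

The tensor $Z$ is a Kronecker product over $4N$ slots, arranged in $2N$
conjugate pairs. Divide the slots into two halves, and match each slot in
the first half with a slot of conjugate type in the second. This identifies
each $H_j$ isometrically with a space $\End(K_j)$, and $Z$ with
$\Theta\boxtimes\bar\Theta$, where $\Theta$ is the Kronecker product over
the first half. We use the following identifications, and call them
\emph{reflections}. In $r_0$, the first half consists of the unconjugated
slots, each matched with its own partner. For two distinct pairs $m,n$ that
both belong to $\chi$ or both to $\psi$, the reflection $r_{mn}$ agrees
with $r_0$ on the other pairs, but places all of pair $m$ in the first half
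and matches it with pair $n$. Thus $r_{mn}$ turns an element $x\otimes y$
in these two positions into the operator $z\mapsto\la y^*,z\ra x$.
Consequently, taking adjoints with respect to $r_{mn}$ amounts to taking
adjoints with respect to $r_0$ and interchanging positions $m$ and $n$.

Put $\Omega_j:=\sum_{x,y}x^{\otimes N}\otimes y^{\otimes N}\in H_j$, where
$x$ and $y$ run through bases of $\End(V_j)$ and $\End(W_j)$ consisting of
positive definite operators. Then $\Omega_j$ is positive definite for
$r_0$. It is also positive definite for every $r_{mn}$, because the operator
$z\mapsto\sum_x\la x,z\ra x$ is positive definite, and likewise for $y$.

Choose an optimal tuple that maximises $M:=\prod_j|\la\Omega_j,a_j\ra|$,
with phases such that all $\la\Omega_j,a_j\ra\geq0$. Fix a reflection.
Lemma~\ref{lm:Schwarz} with $\Omega=\Theta\Theta^*$ shows that the tuples
$(|a_j|)_j$ and $(|a_j^*|)_j$ are both optimal. Therefore $M>0$, and
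\[ M^2\leq\prod_j\tr(\Omega_j|a_j|)\tr(\Omega_j|a_j^*|)\leq M^2. \]
So Lemma~\ref{lm:Schwarz} holds with equality for each pair
$\Omega_j,a_j$, and by the choice of phases $a_j=|a_j|$. Hence $a_j$ is
self-adjoint for $r_0$ and for all $r_{mn}$. It is then fixed by all the
interchanges, which proves the claim.

Let $d_j$ be the dimension of $S^N\End(V_j)\otimes S^N\End(W_j)$. By Schur's
lemma,
\[ a_j=d_j\int\la x^{\otimes N}\otimes y^{\otimes N},a_j\ra\,
x^{\otimes N}\otimes y^{\otimes N}\,dx\,dy, \]
where we integrate over unit spheres with their invariant probability
measures. It follows that
$\inj Z\leq d_1\cdots d_p\,\gamma(\chi)^{2N}\gamma(\psi)^{2N}$. The $d_j$
grow polynomially in $N$, so taking $2N$-th roots and letting $N\to\infty$
finishes the proof.
\end{proof}

\section{Folding the flattening variety}\label{sec:Fold}

Suppose that $p=2q$, and put $I:=[q]$ and $J:=[p]-I$. The \emph{fold} of
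$\omega\in V_{[p]}$ is the same vector regarded as a $q$-tensor
\[ \omega^\natural\in(V_1\otimes V_{q+1})\otimes\cdots\otimes
(V_q\otimes V_{2q}). \]
Folding is an isometry, every flattening of $\omega^\natural$ is a
flattening of $\omega$, and $(\chi\otimes\xi)^\natural=\chi\boxtimes\xi$ for
$\chi\in V_I$ and $\xi\in V_J$.

\begin{prop}\label{prop:Fold}
Every $\omega\in\Yp{p}$ satisfies
$\gamma^*(\omega)\leq k^{\lceil\log p\rceil}\|\omega\|$.
\end{prop}

\begin{proof}
After adding one-dimensional factors, $p$ is a power of two. The case $p=1$
is clear, so by induction it suffices to show that
\begin{equation}\label{eq:fold}
\gamma^*(\omega)\leq k\,\gamma^*(\omega^\natural).
\end{equation}
There is a subspace $U\subseteq V_I$ of dimension $r\leq k$ with
$\omega\in U\otimes V_J$. Equip $U$ with the norm $\gamma^*$ of $q$-tensors.
By Auerbach's lemma, $U$ has a basis $\phi_1,\ldots,\phi_r$ of vectors of
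norm one whose coordinate functionals also have norm one. By Hahn--Banach
these functionals have the form $\la\chi_i,\cdot\ra$ with $\chi_i\in V_I$ and
$\gamma(\chi_i)=1$. Write $\omega=\sum_i\phi_i\otimes\psi_i$. For every
$\xi\in V_J$, Theorem~\ref{thm:Mult} gives
\[ |\la\xi,\psi_i\ra|=|\la\chi_i\otimes\xi,\omega\ra|
=|\la\chi_i\boxtimes\xi,\omega^\natural\ra|
\leq\gamma(\xi)\,\gamma^*(\omega^\natural). \]
Hence $\gamma^*(\psi_i)\leq\gamma^*(\omega^\natural)$, and \eqref{eq:fold}
follows from \eqref{eq:dualprod}.
\end{proof}

Main Theorem III needs a version of \eqref{eq:fold} that tolerates errors
without amplifying them. Hahn--Banach extensions may have large Euclidean
norm, so we replace them by resolvents.

\begin{lm}\label{lm:RobustFold}
Let $\omega\in V_I\otimes V_J$ have norm at most one and matrix rank at most
$k$. Suppose that $\omega^\natural$ lies within distance $\eta$ of a tensor
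$\phi$ with $\gamma^*(\phi)\leq\Gamma$, where $\Gamma\geq1$. Let $0<\eps<1$
and $M:=4k^{3/2}\Gamma/\eps^2$. Then $\omega$ lies within distance
$\eta+\eps$ of a tensor $\phi'$ with $\gamma^*(\phi')\leq C_0M\log^3M$.
\end{lm}

\begin{proof}
Let $m$ be the least positive integer with $2^{m/2}\geq m^2M$. Then
$2^{m/2}\leq\sqrt2\,m^2M$ and $m=O(\log M)$. Let
$\omega=\sum_is_ie_i\otimes f_i$ be a singular value decomposition with at
most $k$ terms, so that $\sum_is_i\leq\sqrt k$.

For $\sigma$ in the compact convex set $\mathcal C$ attached to $V_I$, put
$A_h:=(1+2^h\sigma)^{-1}$ for $1\leq h\leq m$. Choose $\sigma$ to minimise
$\sum_{h,i}\la e_i,A_he_i\ra$. Differentiating along the segment from
$\sigma$ to any $\sigma'\in\mathcal C$, we find
\[ \sum_{h,i}2^h\la A_he_i,\sigma'A_he_i\ra
\leq\sum_{h,i}\la e_i,2^h\sigma A_h^2e_i\ra\leq mk. \]
Put also $A_0:=1$ and $A_{m+1}:=0$. Then $A_0\geq A_1\geq\cdots\geq A_{m+1}$,
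and by \eqref{eq:gamma}
\[ \gamma(A_he_i)\leq\sqrt{mk}\;2^{-h/2}\qquad(0\leq h\leq m+1). \]
Construct $\tau$ and $B_0,\ldots,B_{m+1}$ on $V_J$ from the $f_i$ in the
same manner, and define
\[ F:=\sum_{h=0}^m(A_h-A_{h+1})\otimes B_{m-h}. \]
Since the differences $A_h-A_{h+1}$ are positive semidefinite and sum to
$1$, we have $0\leq F\leq1$. We take $\phi':=(1-F)\omega$.

By Theorem~\ref{thm:Mult} and the triangle inequality,
\[ \gamma((F\omega)^\natural)\leq\sqrt k\,(m+1)\cdot2mk\,2^{-m/2}
\leq4m^2k^{3/2}2^{-m/2}\leq\eps^2/\Gamma. \]
Therefore
\[ \|F\omega\|^2\leq\la F\omega,\omega\ra
=\la(F\omega)^\natural,\omega^\natural-\phi\ra+\la(F\omega)^\natural,\phi\ra
\leq\eta\|F\omega\|+\eps^2, \]
so that $\|\omega-\phi'\|=\|F\omega\|\leq\eta+\eps$. On the other hand, from
$1-A_h\leq2^h\sigma$ and $1-B_h\leq2^h\tau$ for $1\leq h\leq m$ we get
\[ 1-F=\sum_{h=0}^{m-1}(A_h-A_{h+1})\otimes(1-B_{m-h})
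\leq m2^{m+1}\,\sigma\otimes\tau. \]
As $\sigma\otimes\tau$ lies in the set $\mathcal C$ attached to $V_{[p]}$,
every $\chi$ satisfies
\[ |\la\chi,\phi'\ra|^2\leq\la\chi,(1-F)\chi\ra\leq m2^{m+1}\gamma(\chi)^2. \]
Thus $\gamma^*(\phi')\leq\sqrt{2m}\,2^{m/2}\leq2m^{5/2}M$.
\end{proof}

\begin{re}
Repeated folding uses only $\lceil\log p\rceil$ flattenings, namely those
given by the binary digits of $j-1$ for $j\in[p]$. So in
Proposition~\ref{prop:Fold}, in the last assertion of Main Theorem I, and in
Main Theorem III it suffices to consider these flattenings.
\end{re}

\section{Osculating spaces and contraction}\label{sec:Osc}

We now remove the dependence on $p$. Let $v=v_1\otimes\cdots\otimes v_p$ with
all $\|v_j\|=1$. The decompositions $V_j=\CC v_j\oplus v_j^\perp$ split
$V_{[p]}$ into orthogonal summands, indexed by the set $S\subseteq[p]$ of
positions where $v_j^\perp$ is chosen. Let $D$ be the operator that acts on
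this summand by $|S|$. Let $\pi_m$ be the projection onto its eigenspace for
the eigenvalue $m$, and put $\pi_{\leq t}:=\pi_0+\cdots+\pi_t$. The image of
$\pi_{\leq t}$ is the $t$-th osculating space of the Segre variety at $v$.

Our first lemma says that this space behaves like a space of $t$-tensors.
The proof uses colour-coding \cite{AYZ}.

\begin{lm}\label{lm:Colour}
Let $\phi\in\Yp[K]{p}$ and $\chi\in V_{[p]}$ have norm one. For every $v$ and
every integer $t\geq1$,
\[ |\la\chi,\pi_{\leq t}\phi\ra|\leq
2\cdot4^t\,K^{\lceil\log t\rceil}\,\inj{\chi}^{1/2}. \]
\end{lm}

\begin{proof}
Clearly $|\la\chi,\pi_0\phi\ra|\leq\inj\chi\leq\inj\chi^{1/2}$. Let
$1\leq m\leq t$. For a map $c:[p]\to[m]$, let $Q_c$ be the projection onto
the sum of those summands for which $c$ maps $S$ bijectively onto $[m]$. The
average of $Q_c$ over all $c$ is $(m!/m^m)\pi_m$, and $m^m/m!\leq e^m$.

Fix $c$, which we may assume surjective, and merge the factors in each fibre
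of $c$. Then $\phi$ becomes an element of $\Yp[K]{m}$, and $Q_c$ becomes the
tensor product of the projections $\pi_1$ of the $m$ spaces $V_{c^{-1}(b)}$.
A vector of norm at most one in the image of such a projection has the form
\[ \int_{|z|=1}z^{-1}\bigotimes_{j\in c^{-1}(b)}(v_j+zw_j)\,dz,
\qquad w_j\perp v_j,\quad\sum_j\|w_j\|^2\leq1, \]
where $dz$ is the invariant probability measure. The integrand is a pure
tensor of norm at most $e^{1/2}$. So the injective norm of $Q_c\chi$ as an
$m$-tensor is at most $e^{m/2}\inj\chi$. By \eqref{eq:compare} and
Proposition~\ref{prop:Fold}, both applied to $m$-tensors,
\[ |\la Q_c\chi,\phi\ra|\leq e^{m/4}\inj\chi^{1/2}K^{\lceil\log m\rceil}. \]
Averaging over $c$ and using $e^{5/4}<4$, we get
$|\la\chi,\pi_m\phi\ra|\leq4^mK^{\lceil\log t\rceil}\inj\chi^{1/2}$. Now sum
over $m$.
\end{proof}

Next we need a criterion for being close to an osculating space. Let $P_j^+$
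and $P_j^-$ be the projections of $V_j\otimes V_j$ onto its symmetric and
alternating parts, and set $L_j:=P_j^++2P_j^-$. For a unit tensor $\phi$
define
\[ \Lambda(\phi):=\la\phi\otimes\phi,
(L_1\otimes\cdots\otimes L_p)(\phi\otimes\phi)\ra\geq1, \]
where $L_j$ acts on the two copies of $V_j$. Note that
$\Lambda(\phi\otimes\psi)=\Lambda(\phi)\Lambda(\psi)$. The \emph{marginal} of
$\phi$ on $I\subseteq[p]$ is the operator on $V_I$ obtained from $\phi\phi^*$
by tracing out the other factors. Its rank is that of the corresponding
flattening.

\begin{lm}\label{lm:Tail}
For every unit tensor $\phi$ there is a $v$ such that
$\|\phi-\pi_{\leq t}\phi\|^2\leq\Lambda(\phi)^3(4/5)^t$ for all $t$.
\end{lm}

\begin{proof}
Let $\rho_j$ be the marginal of $\phi$ on $\{j\}$, and let $v_j$ be a unit
eigenvector for its largest eigenvalue $\lambda_j$. The expectation of $P_j^-$
in $\phi\otimes\phi$ is $(1-\tr\rho_j^2)/2\geq(1-\lambda_j)/2$, and
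$\sum_j(1-\lambda_j)=\la\phi,D\phi\ra$. Since
$\bigotimes_jL_j=2^{\sum_jP_j^-}$, two applications of Jensen's inequality
give
\[ \Lambda(\phi)\geq2^{\la\phi,D\phi\ra/2},\qquad
\la\phi,2^{-D}\phi\ra\geq2^{-\la\phi,D\phi\ra}\geq\Lambda(\phi)^{-2}. \]
Let $D_j$ be the projection of $V_j$ onto $v_j^\perp$. We claim that
$(5/4)^{D_j}\otimes2^{-D_j}\leq L_j$. This is clear on $\CC v_j\otimes v_j$
and on $v_j^\perp\otimes v_j^\perp$. The orthogonal complement of these two
spaces is a sum of invariant planes with bases $w\otimes v_j,\ v_j\otimes w$,
and there the difference of the two sides is
\[ \begin{bmatrix}3/2&-1/2\\-1/2&3/2\end{bmatrix}
-\begin{bmatrix}5/4&0\\0&1/2\end{bmatrix}
=\begin{bmatrix}1/4&-1/2\\-1/2&1\end{bmatrix}\geq0. \]
Taking the tensor product over $j$ yields
$\la\phi,(5/4)^D\phi\ra\la\phi,2^{-D}\phi\ra\leq\Lambda(\phi)$. Hence
$\la\phi,(5/4)^D\phi\ra\leq\Lambda(\phi)^3$, and Markov's inequality
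concludes the proof.
\end{proof}

Even for a sum of two pure tensors, $\Lambda$ can be exponentially large in
$p$. We now show that suitable contractions of a tensor in $\Yp{p}$ have small
$\Lambda$, and that there are enough of them to detect any correlation.

\begin{prop}\label{prop:Contract}
Let $\omega\in\Yp{p}$ and $\chi\in V_{[p]}$ be unit tensors with
$|\la\chi,\omega\ra|\geq\eps$, and put $\delta:=\eps^8/k^{10}$. Then there is
a unit tensor $\phi\in\Yp[k^2]{p}$ with
$|\la\chi,\phi\ra|^2\geq\delta\Lambda(\phi)$.
\end{prop}

\begin{proof}
For $J\subseteq[p]$ put $P_J^+:=\bigotimes_{j\in J}P_j^+$ and
\[ m_J:=\Big\la\omega\otimes\omega,
\Big(P_J^+\otimes\bigotimes_{j\notin J}L_j\Big)(\omega\otimes\omega)\Big\ra
\geq0. \]
Because $(P_j^++L_j)/2=1$, the average of $m_J$ over all $2^p$ subsets is $1$.
So we can fix a partition $[p]=I\sqcup J$ with $m_I+m_J\leq2$, and hence with
$m_Im_J\leq1$. Empty parts are allowed, with $V_\emptyset=\CC$.

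By Schur's lemma and Carath\'eodory's theorem, $P_j^+$ is a finite sum of
operators $(u\otimes u)(u\otimes u)^*$ with $u\in V_j$. Multiplying these
sums, we get
\[ P_J^+=\sum_u(u\otimes u)(u\otimes u)^* \]
for a finite family of pure tensors $u\in V_J$. Let $\omega_u\in V_I$ be the
contraction given by $\la x,\omega_u\ra=\la x\otimes u,\omega\ra$. For
$\omega_u\neq0$ put $\mu_u:=\|\omega_u\|^4$ and
$\phi_u:=\omega_u/\|\omega_u\|$. All flattenings of $\phi_u$ have rank at most
$k$, and
\[ \sum_u\mu_u\Lambda(\phi_u)=m_J. \]
Write $\rho_A$ for the marginal of $\omega$ on $A$. We claim that
\begin{equation}\label{eq:frame}
\nu_I:=\sum_u\mu_u\,\phi_u\phi_u^*\ \geq\ \rho_I^2/k.
\end{equation}

First we recall why $\rho_J\leq k\,\rho_A\otimes1$ for all $A\subseteq J$;
compare \cite{TH}. Write $\rho_J=\sum zz^*$. Each $z$ lies in
$(\operatorname{im}\rho_A)\otimes V_{J-A}$, so it has a singular value
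decomposition $z=\sum_iz_i$ in $V_A\otimes V_{J-A}$ with at most $k$ terms. By
Cauchy--Schwarz,
$zz^*\leq k\sum_iz_iz_i^*\leq k\,\tr_{J-A}(zz^*)\otimes1$. Summing over $z$
gives the inequality.

Now take $x\in V_I$, and define $y\in V_J$ by
$\la u,y\ra=\la x\otimes u,\omega\ra$ for all $u\in V_J$. The operator $P_J^+$
is the average, over $A\subseteq J$, of the operators that interchange the two
copies of $V_A$. Therefore
\begin{align*}
\la x,\nu_Ix\ra&=\sum_u\la u,\rho_Ju\ra\,|\la u,y\ra|^2
=\tr\big(P_J^+(\rho_J\otimes yy^*)\big)\\
&=2^{-|J|}\sum_{A\subseteq J}\la y,(\rho_A\otimes1)y\ra
\geq\frac1k\la y,\rho_Jy\ra=\frac1k\la x,\rho_I^2x\ra,
\end{align*}
which proves \eqref{eq:frame}. Interchanging $I$ and $J$ gives weights
$\mu'_w$ and unit tensors $\phi'_w\in V_J$ with
$\sum_w\mu'_w\Lambda(\phi'_w)=m_I$ and
$\nu_J:=\sum_w\mu'_w\phi'_w(\phi'_w)^*\geq\rho_J^2/k$.

Let $\omega=\sum_is_ie_i\otimes f_i$ be a singular value decomposition in
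$V_I\otimes V_J$, and put $c_i:=|\la\chi,e_i\otimes f_i\ra|\leq1$. There are at
most $k$ terms, so $s_ic_i\geq\eps/k$ for some $i$. It follows that
\begin{align*}
\sum_{u,w}\mu_u\mu'_w\,|\la\chi,\phi_u\otimes\phi'_w\ra|^2
&=\la\chi,(\nu_I\otimes\nu_J)\chi\ra
\geq k^{-2}\|(\rho_I\otimes\rho_J)\chi\|^2\geq k^{-2}s_i^8c_i^2\\
&\geq\delta\geq\delta\,m_Im_J
=\delta\sum_{u,w}\mu_u\mu'_w\,\Lambda(\phi_u\otimes\phi'_w).
\end{align*}
So $\phi:=\phi_u\otimes\phi'_w$ has the required property for some $u$ and $w$.
\end{proof}

Together these three results give the statement behind Main Theorems I and II.
Observe that it assumes nothing about the flattenings of $\chi$.

\begin{thm}\label{thm:Corr}
Let $k\geq2$ and $0<\eps\leq1$. If $\omega\in\Yp{p}$ and $\chi\in V_{[p]}$ are
unit tensors with $|\la\chi,\omega\ra|\geq\eps$, then
$\inj\chi\geq k^{-4\log\log k}(\eps/k)^{C_1}$.
\end{thm}

\begin{proof}
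Take $\delta$ and $\phi$ from Proposition~\ref{prop:Contract}, and write
$\Lambda:=\Lambda(\phi)$. Then $\delta\leq\delta\Lambda\leq1$. Take $v$ from
Lemma~\ref{lm:Tail}, and let $t$ be the least integer with
$(5/4)^t\geq4\delta^{-3}$. Then
$\|\phi-\pi_{\leq t}\phi\|^2\leq(\delta\Lambda)^3/4\leq\delta\Lambda/4$, so that
\[ |\la\chi,\pi_{\leq t}\phi\ra|\geq\tfrac12\sqrt{\delta\Lambda}
\geq\tfrac12\sqrt\delta. \]
Lemma~\ref{lm:Colour} with $K=k^2$ now yields
\[ \inj\chi\geq\delta\,16^{-t-1}\,k^{-4\lceil\log t\rceil}. \]
We have $t\leq C_2\log(k/\eps)$, so $\delta\,16^{-t-1}$ is bounded below by a
fixed power of $\eps/k$. Finally, $\log(1+x)\leq2x$ for $x\geq0$ gives
\[ \log t\leq\log C_2+\log\log k+2\,\frac{\log(1/\eps)}{\log k}, \]
and hence
$k^{4\lceil\log t\rceil}\leq k^{4\log\log k}\,k^{4+4\log C_2}\,\eps^{-8}$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:Proofs}

\begin{proof}[Proof of Main Theorem I]
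Put $B:=k^{4\log\log k}(2k/\eps)^{C_1}$. By Theorem~\ref{thm:Corr}, a unit
tensor $\chi$ satisfies $|\la\chi,\omega\ra|<\eps/2$ or $B\inj\chi\geq1$. In
both cases, and then by homogeneity for all $\chi$,
\begin{equation}\label{eq:support}
|\la\chi,\omega\ra|\leq\tfrac\eps2\|\chi\|+B\inj\chi.
\end{equation}
Lemma~\ref{lm:Maurey} with $R=\lceil4B^2/\eps^2\rceil$ gives an approximation
with error at most $\eps$ whose terms have total norm $B$. The last assertion
follows from Proposition~\ref{prop:Fold} and Lemma~\ref{lm:DualToRank}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Waring}]
Regard $f$ as a unit tensor $\omega\in S^pV\subseteq V^{\otimes p}$; it lies in
$\Yp{p}$. By Banach's theorem \cite{Ban}, the injective norm of a symmetric
tensor $\chi$ equals $\max_{\|x\|=1}|\la x^{\otimes p},\chi\ra|$. So we can
start from \eqref{eq:support} for symmetric $\chi$ and carry out the proof of
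Lemma~\ref{lm:Maurey} inside $S^pV$, with $p$-th powers in place of pure
tensors.
\end{proof}

\begin{proof}[Proof of Main Theorem II]
Let $\omega\in\Yp{p}$ have norm one. By Proposition~\ref{prop:Fold} and
\eqref{eq:compare},
\[ 1\leq\gamma^*(\omega)\gamma(\omega)\leq
k^{\lceil\log p\rceil}\inj\omega^{1/2}. \]
This gives the lower bound when $q=p$. When $q=\lfloor\log k\rfloor$, the lower
bound is Theorem~\ref{thm:Corr} with $\chi=\omega$ and $\eps=1$; note that
$q\geq2$.

For the upper bound put $N:=\lfloor(\log k)/q\rfloor\geq(\log k)/(2q)$, and let
$\omega$ be $\mathrm{det}_q^{\boxtimes N}$ with $p-q$ one-dimensional factors
added. Its flattenings have rank at most $2^{qN}\leq k$. By \eqref{eq:compare},
Theorem~\ref{thm:Mult}, Example~\ref{ex:det} and $q!\geq q^{q/2}$,
\[ \inj\omega\leq\gamma(\mathrm{det}_q)^N\leq(q!)^{-N/4}\leq q^{-qN/8}
\leq k^{-(\log q)/16}.\qedhere \]
\end{proof}

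\begin{proof}[Proof of Main Theorem III]
We may assume that $p=2^l$ and that $C_0\geq1$. Put $\eta:=\eta_k(\omega)$,
$\eps':=\eps/(2l)$ and $A:=4C_0k^{3/2}/\eps'^2$, and define
\[ \Gamma_0:=1,\qquad\Gamma_i:=A\Gamma_{i-1}\log^3(A\Gamma_{i-1}). \]
Let $\omega^{(i)}$ be the $2^i$-tensor obtained by folding $\omega$ exactly
$l-i$ times. We show by induction that $\omega^{(i)}$ lies within
$i(2\eta+\eps')$ of a tensor $\phi$ with $\gamma^*(\phi)\leq\Gamma_i$. This is
clear for $i=0$. For $i>0$, truncate the singular value decomposition of
$\omega^{(i)}$, with respect to the two halves of its factors, to $k$ terms.
The result $\omega'$ has norm at most one and lies within $\eta$ of
$\omega^{(i)}$. Its fold therefore lies within $(i-1)(2\eta+\eps')+\eta$ of a
tensor with $\gamma^*\leq\Gamma_{i-1}$. Lemma~\ref{lm:RobustFold}, applied to
$\omega'$ with $\eps'$ in place of $\eps$, completes the induction step.

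A second induction shows that $\Gamma_i\leq(Al)^{13i}$ for $i\leq l$. Indeed,
the bound for $i-1$ gives $\log(A\Gamma_{i-1})\leq13l\log(Al)\leq13(Al)^2$, and
$13^3A(Al)^6\leq(Al)^{13}$ because $A\geq4$. So $\omega$ lies within
$2l\eta+\eps/2$ of a tensor with $\gamma^*\leq(Al)^{13l}$. Apply
Lemma~\ref{lm:DualToRank} to that tensor with error $\eps/2$.
\end{proof}

\section{Exact rank?}\label{sec:Exact}

Our theorems are metric statements. The number of terms grows as $\eps\to0$, so
they give no bound on the border rank of a tensor in $\Yp{p}$, and they do not
address the ideal-theoretic conjecture in \cite{DK}. The exact analogue of
Main Theorem I would be the following.

\begin{conj}
Every complex tensor in $\Yp{p}$ has border rank at most $k^{O(\log\log k)}$.
\end{conj}

To follow our route one would need, at the least, an algebraic substitute for
$\gamma$: an invariant that controls border rank, is multiplicative under
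Kronecker products, and has an extension property like Hahn--Banach.

It is also worth separating what is sharp from what may not be. The factor
$\log\log k$ is necessary for the correlation with a pure tensor, by Main
Theorem II. It is necessary for the total norm of the terms in Main Theorem I
as well, because $\|\omega-\sum_r\omega_r\|\leq1/2$ forces
$\inj\omega\sum_r\|\omega_r\|\geq1/2$. We do not know whether it is necessary
for the \emph{number} of terms.

Finally, complex scalars are essential. For $x=(1,\sqrt{-1})/\sqrt2$, the real
unit tensor $(x^{\otimes p}+\bar x^{\otimes p})/\sqrt2$ lies in $\Yp[2]{p}$,
but its inner product with any pure unit tensor over $\RR$ is at most
$2^{-(p-1)/2}$.

\end{document}
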